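\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calC}{\mathcal C}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\calY}{\mathcal Y}
\newcommand{\sfp}{\mathsf p}
\newcommand{\tp}{\mathsf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Scarring with random matrix statistics]{Scarring for Quantum Maps with Random Matrix Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Anosov symplectic maps of tori, of any prescribed finite smoothness, that satisfy the Bohigas--Giannoni--Schmit conjecture and violate Quantum Unique Ergodicity. Their quantizations have simple spectrum, all local correlations of the eigenphases converge to those of the circular unitary ensemble, and for every value of Planck's constant there is an eigenfunction concentrated on an invariant Lagrangian torus. The dimension of the torus grows with the smoothness.
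\end{abstract}

\maketitle

\section{Introduction}
Two conjectures describe the quantization of a typical chaotic system. Quantum Unique Ergodicity (QUE) predicts that all eigenfunctions equidistribute \cite{RS}. The conjecture of Bohigas, Giannoni and Schmit (BGS) predicts that, on the scale of their mean spacing, the eigenvalues are distributed like those of a large random matrix \cite{BGS}. The first counterexamples to QUE among chaotic maps, the cat map \cite{FND} and the Walsh quantized baker map \cite{AN}, have very degenerate spectra. This raised the question of whether a failure of QUE must be accompanied by an anomaly in the spectrum (see \cite[\S2]{AKN}).

Kelmer found scarring on invariant co-isotropic tori, both for linear maps \cite{K1} and for nonlinear perturbations \cite{K2}, and showed that it is compatible with a simple spectrum \cite{K3}. The propagators in \cite{K3} are weighted permutation matrices, however. Their spectrum is a union of arithmetic progressions, one for each cycle, and nothing makes different progressions repel. So it remained possible that scarring cannot occur once the spectrum is of random matrix type.

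To exclude this one has to verify BGS for a fixed Anosov map. For perturbed cat maps there is good numerical evidence \cite{BO}. The closest rigorous results in the literature known to us treat smoothed counting functions, on scales much larger than the mean spacing, averaged over an ensemble. Rudnick \cite{Rud} considers surfaces of large genus, and Moy \cite{Moy} considers the $\hbar$-dependent random perturbations of \cite{IV}.

We will work with maps of $\bbT^{4d}$, with coordinates $p=(p_1,p_2)$ and $q=(q_1,q_2)$ in $\bbT^d\times\bbT^d$. Let $C=\diag(-1,1,\dots,1)$, of size $d$, and put
\[
\Phi_g\begin{pmatrix}p\\q\end{pmatrix}=\begin{pmatrix}Tq-HTp+\nabla g(-Tp)\\-Tp\end{pmatrix},\qquad
T=\begin{pmatrix}0&I\\C&0\end{pmatrix},\quad H=\begin{pmatrix}0&3I\\3I&0\end{pmatrix}.
\]
If $g$ is small in $C^2(\bbT^{2d})$, this is a symplectic Anosov diffeomorphism. Its quantization $U_N(\Phi_g)$ is a unitary matrix of size $N^{2d}$. If $g(0,q_2)=0$ for all $q_2$, the Lagrangian torus $X_0=\{q_1=0,\ p_2=0\}$ is invariant.

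The function $g$ is drawn at random, once and for all. Write $e(x)=e^{2\pi ix}$, fix $s>2$ and $a>0$, and let
\[
\tilde g(q)=a\sum_{n\in\bbZ^{2d}}\frac{\gamma_n\,e(n\cdot q)}{(1+|n|)^{s+d}},\qquad g(q_1,q_2)=\tilde g(q_1,q_2)-\tilde g(0,q_2).
\]
Here the $\gamma_n$ are standard complex Gaussians, independent apart from the relation $\gamma_{-n}=\bar\gamma_n$. Almost surely $g$ is of class $C^r$ for every $r<s$. The map $\Phi_g$ is Anosov with positive probability, and this probability tends to $1$ as $a\to0$.

For a unitary matrix with eigenphases $\theta_1,\dots,\theta_D$ and $f\in C_c^\infty(\bbR^{n-1})$, the $n$-level correlation is
\[
\mathcal R(f)=\frac1D\sum_{i_1,\dots,i_n\ \mathrm{distinct}}f\Big(\frac{D(\theta_{i_2}-\theta_{i_1})}{2\pi},\dots,\frac{D(\theta_{i_n}-\theta_{i_1})}{2\pi}\Big),
\]
with differences taken in $(-\pi,\pi]$. A sequence of matrices has \emph{CUE statistics} if, for all $n\ge2$ and all $f$,
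\[
\mathcal R(f)\to\mathcal R_\infty(f)=\int f(r_2,\dots,r_n)\det\Big[\frac{\sin\pi(r_i-r_j)}{\pi(r_i-r_j)}\Big]_{i,j=1}^n dr_2\cdots dr_n\qquad(r_1=0).
\]
By inclusion-exclusion, the spacing distribution then also converges to that of the circular unitary ensemble \cite{KS}.

\begin{thm}\label{t:main}
Let $s>2$ and $d\geq400s^2$. For almost every $g$:
\begin{enumerate}
\item the spectrum of $U_N(\Phi_g)$ is simple for every $N$;
\item for every $N$ there is an eigenfunction $\psi_0$, and the Wigner distributions of these eigenfunctions converge to Lebesgue measure on $X_0$;
\item the full sequence $U_N(\Phi_g)$, $N\to\infty$, has CUE statistics.
\end{enumerate}
\end{thm}

Thus BGS does not imply QUE. The proof also covers perturbations that are not required to preserve $X_0$.

\begin{thm}\label{t:free}
For the same $s$ and $d$, and almost every $\tilde g$, the matrices $U_N(\Phi_{\tilde g})$ have simple spectrum and CUE statistics.
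\end{thm}

\begin{rem}
The classical map does not depend on $N$, and $\mathcal R(f)$ involves no average over $g$. On the other hand, the smoothness is finite and the dimension is large; we have not optimized the bound on $d$. The proof uses Fourier coefficients of $g$ of frequency about $N$. Their effect is of size $N^{1-s}$, which in high dimension far exceeds the mean spacing. The proof of (3) uses that the map twists the fibres $\{q=\mathrm{const}\}$, but not that it is hyperbolic. We obtain nothing for $C^\infty$ maps or on $\bbT^2$.
\end{rem}

\begin{rem}
The eigenfunction $\psi_0$ arises by Kelmer's mechanism. For (3) we follow the dynamical strategy of random matrix theory \cite{EY}. We estimate the resolvent along random characteristics, as in \cite{SW,AL,DY}. We compare with a matrix Brownian motion by means of eigenvector estimates, as in \cite{XYYY}, and treat that motion by Johansson's contour integrals \cite{Joh} (see also \cite{CNV}). The difficulty here is that the only randomness is a diagonal matrix, whose independent part is very small. It is overcome in Lemma~\ref{l:start} and Propositions~\ref{p:local} and~\ref{p:vectors}.
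\end{rem}

\section{Background}
\subsection{Classical dynamics}
Since $T$ is orthogonal, $\Phi_g$ sends $(p,q)$ to the point $(p',q')$ determined by
\[
p=-T^\tp q',\qquad p'=Tq+Hq'+\nabla g(q').
\]
It has the generating function $q'\cdot Tq+3q_1'\cdot q_2'+g(q')$, and so it is symplectic. An eigenvalue $\lambda$ of the linear map $\Phi_0$ makes $\lambda T^\tp+H+\lambda^{-1}T$ singular. This is impossible for $|\lambda|=1$, because $\|Hq\|=3\|q\|$. Hence $\Phi_0$ is hyperbolic, and $\Phi_g$ is Anosov for $g$ small in $C^2$. If $q_1=p_2=0$, then $q_1'=0$ and $p_2'=\nabla_{q_2}g(0,q_2')=0$, so $X_0$ is invariant.

\subsection{Quantum dynamics}
The states are functions on $(\bbZ/N\bbZ)^{2d}$. As in \cite{K2,K3}, the propagator is the quantized linear map followed by multiplication by $e(Ng(x/N))$:
\[
U_N(\Phi_g)=e^{i\Lambda}F,\qquad \Lambda_x=2\pi Ng\Big(\frac xN\Big),\qquad F_{xy}=N^{-d}e\Big(\frac{x\cdot Ty+3x_1\cdot x_2}{N}\Big).
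\]
We identify functions of $x$ with diagonal matrices, and write $\sfp_x$ for the projection on the coordinate $x$.

Let $Z=\{x:x_1=0\}$ and let $\psi_0=N^{-d/2}1_Z$. Summing over $y_2$ gives $F\psi_0=\psi_0$. Since $\Lambda=0$ on $Z$, the function $\psi_0$ is an eigenfunction of $U_N(\Phi_g)$. For large $N$, the expectation in $\psi_0$ of the quantization of $e(m\cdot p+n\cdot q)$ is $1$ if $m_1=n_2=0$, and $0$ otherwise. This proves part (2) of Theorem~\ref{t:main}.

\section{Proof of Theorems \ref{t:main} and \ref{t:free}}
We write out the proof of Theorem~\ref{t:main}. For Theorem~\ref{t:free}, read it with $Z=\emptyset$, $S(\theta)=F$ and $\Pi=0$.

From now on $G$ is the complement of $Z$, and
\[
D=|G|\sim N^{2d},\qquad K=N^{2s+1},\qquad \ell=\lfloor N^{1/(2s)}\rfloor .
\]
The assumption on $d$ gives $\ell^d\geq K^{70}$ and $D\ge K^{200}$ for large $N$.

Implied constants may depend on $s,d,a$ and $f$. We write $X\prec X'$ if, for all $\varepsilon,L>0$ and large $N$, we have $|X|\leq D^\varepsilon X'$ outside an event of probability $D^{-L}$. The same notation is used for deterministic quantities. Our resolvent expressions are bounded by powers of $D$, and are H\"older continuous in their parameters with constants $\prec D^{O(1)}$. So such estimates pass to expectations and hold simultaneously in the parameters.

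We denote the operator norm by $\|\cdot\|$, the Hilbert--Schmidt norm by $\|\cdot\|_2$ and the entrywise product by $\circ$. We use Schur's two bounds. First, $\|A\circ A'\|$ is at most the largest $\ell^2$ norm of a row of $A$ times the largest $\ell^2$ norm of a column of $A'$. Second, $\|A\circ A'\|\le\max_xA_{xx}\|A'\|$ if $A\geq0$.

We also use the concentration inequality for matrix martingales \cite{BGM}. If the $b_x$ are independent Brownian motions and the adapted matrices $A_x$ satisfy $\int(\|\sum A_xA_x^*\|+\|\sum A_x^*A_x\|)\leq v$, then $\sup\|\int\sum A_x\,db_x\|\prec\sqrt v$.

\subsection{Spectrum}\label{s:spectrum}
We first eliminate the sites of $Z$, which carry no randomness. The block $F_{ZZ}$ is the projection on $\psi_0$. Unitarity of $F$ then shows that $\Pi=F_{ZG}^*F_{ZG}$ is a projection of rank $N^d-1$, that $F_{GG}\Pi=0$, and that
\[
S(\theta)=F_{GG}+e^{-i\theta}F_{GZ}F_{ZG}=S(0)e^{-i\theta\Pi}
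\]
is unitary. Put $V(\theta)=e^{i\Lambda}S(\theta)$. Label its eigenphases continuously and in increasing order as $\alpha_j(\theta)$, $j\in\bbZ$, with $\alpha_{j+D}=\alpha_j+2\pi$. If $u_j$ is the corresponding unit eigenvector, then
\begin{equation}\label{e:speed}
\alpha_j'=-\langle\Pi u_j,u_j\rangle\in[-1,0]
\end{equation}
almost everywhere. Hence there is a unique $\theta_j$ with $\alpha_j(\theta_j)=\theta_j$, and for every $E$
\begin{equation}\label{e:compare}
|\theta_j-E|\leq|\alpha_j(E)-E|\leq2|\theta_j-E|.
\end{equation}

\begin{prop}\label{p:spectrum}
The $\theta_j$ are the eigenphases of $U_N(\Phi_g)$ on $\psi_0^\perp$, with multiplicity and repeated with period $2\pi$.
\end{prop}
\begin{proof}
For $u\perp\psi_0$, the equation $U_N(\Phi_g)u=e^{i\theta}u$ reads $u_Z=e^{-i\theta}F_{ZG}u_G$ on $Z$. On $G$ it then becomes $V(\theta)u_G=e^{i\theta}u_G$.
\end{proof}

\subsection{Multiplicities}
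The vector $(\Lambda_x)_{x\in G}$ is a nondegenerate Gaussian, and the discriminant of $e^{i\Lambda}F$ is analytic in it. So part (1) follows from the next lemma.
\begin{lem}
The discriminant does not vanish identically.
\end{lem}
\begin{proof}
Suppose it does. Where the number of distinct eigenvalues is maximal, there is a locally smooth eigenvalue of constant multiplicity at least two. Let $P$ be its spectral projection. Differentiating with respect to $\Lambda_x$ shows that $P\sfp_xP$ is a multiple of $P$ for each $x\in G$. Its rank is at most one, so it is zero. The eigenspace is therefore supported on $Z$, and consists of eigenvectors of $F_{ZZ}$ with eigenvalue of modulus one. These form a space of dimension at most one, a contradiction.
\end{proof}

\subsection{The random phases}
For $c=(c_1,c_2)\in(\bbZ/\ell\bbZ)^{2d}$ let
\[
\chi_c(x)=\chi\Big(\frac xN-\frac c\ell\Big),\qquad \chi(q)=\prod_{j=1}^{2d}\Big(\frac{\sin\pi\ell q^{(j)}}{\ell\sin\pi q^{(j)}}\Big)^2,
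\]
where the $q^{(j)}$ are the coordinates of $q$. These functions are nonnegative and sum to one. On the cell $G_c=\{x\in G:x/N\in c/\ell+[-\frac1{2\ell},\frac1{2\ell})^{2d}\}$ we have $\chi_c\geq b:=(2/\pi)^{4d}$. If $c\in\calC:=\{c:c_1\neq0\}$, then $\chi_c$ vanishes on $Z$.

\begin{lem}
For large $N$ we have the equality in law, on $G$,
\[
\Lambda=\Lambda'+\sum_{c\in\calC}\vartheta_c\chi_c+B(1/K).
\]
The three terms are independent, the $\vartheta_c$ are independent centered Gaussians of variance $N^{1/2}$, and the $B_x(t)$ are independent Brownian motions.
\end{lem}
\begin{proof}
For real $\varphi$ put $\hat\varphi(n)=\sum_x\varphi_xe(n\cdot x/N)$. The variance of $\sum_x\varphi_x\,2\pi N\tilde g(x/N)$ is
\[
v\asymp N^2\sum_n(1+|n|)^{-2s-2d}|\hat\varphi(n)|^2 .
\]
Restricting $n$ to a period gives $v\gtrsim N^{2-2s}\|\varphi\|^2$. The Fourier coefficients of $\chi$ are at most $\ell^{-2d}$ and are supported in $|n|_\infty<\ell$. Hence
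\[
\sum_c\langle\varphi,\chi_c\rangle^2\lesssim\ell^{-2d}\sum_{|n|_\infty<\ell}|\hat\varphi(n)|^2\lesssim\ell^{2s}N^{-2}v\leq v/N.
\]
So the covariance of $2\pi N\tilde g(x/N)$ dominates $K^{-1}I+N^{1/2}\sum_{\calC}\chi_c\chi_c^\tp$, and the decomposition holds for $\tilde g$. The subtracted values $\tilde g(0,x_2/N)$ involve neither $\vartheta$ nor $B|_G$, and we absorb them in $\Lambda'$.
\end{proof}

Fix $E\in\bbR$; all estimates will be uniform in $E$. Put
\[
U_0=e^{i\Lambda'+i\sum\vartheta_c\chi_c}S(E),\qquad U_t=e^{iB(t)}U_0,
\]
so that $U_{1/K}$ has the law of $V(E)$. For $|z|<1$ let $\eta=1-|z|^2$ and
\[
Q=Q_t(z)=\sum_{m\geq1}z^mU_t^m,\qquad R=1+Q,\qquad P=1+Q+Q^*=\eta RR^*.
\]
Let $J$ be the projection on the constant functions and $J^\perp=1-J$. We write $A^\sharp$ for any of $A,A^\tp,A^*,\bar A$, and put
\[
\kappa(A)=\max\big(\|A\circ A\|,\ \|A\circ A^\tp\|,\ \|A\circ A^*\|,\ \|J^\perp(A\circ\bar A)J^\perp\|\big).
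\]

\begin{lem}\label{l:start}
We have $\kappa(U_0)+\max|(U_0)_{xy}|\prec N^{-1/2}$. For $t\leq1/K$ and $\eta\geq K^{-10}$ we have $\max|Q_t(z)_{xy}|\prec K^{-20}$.
\end{lem}
\begin{proof}
The entries of $S(E)$ are at most $2N^{-d}$, and the rows and columns of $F_{GZ}F_{ZG}$ have norm at most $N^{-d/2}$. The matrix $F\circ\bar F$ is constant. Up to diagonal unitary factors, the other three products $F\circ F^\sharp$ have entries $N^{-2d}e(x\cdot Ly/N)$, where $L$ is $2T$ or $T\pm T^\tp$. In each case $L\neq0$, so the squared norm is $N^{-2d}\#\ker(L\bmod N)\lesssim1/N$. This proves the first claim.

For the second, condition on $\Lambda'$ and $B$, and put $f_c(\vartheta)=(U_t^{m-1}1_{G_c}U_t)_{xy}$. By Cauchy--Schwarz and the bound on the entries of $U_t$,
\[
\sum_{c\in\calC}|f_c|^2\lesssim\ell^{-2d},\qquad \Big|\sum_{c\notin\calC}f_c\Big|\lesssim\ell^{-d/2}.
\]
Fix an integer $p$ and write $(\sum_{\calC}f_c)^p=\sum_{\mathbf c}f_{\mathbf c}$, where $f_{\mathbf c}=f_{c^1}\cdots f_{c^p}$. Expanding over paths shows that $f_{\mathbf c}$ is a finite combination of exponentials $e^{i\xi\cdot\vartheta}$. Every frequency $\xi$ has nonnegative coordinates, with $\sum_c\xi_c\leq pm$ and $\xi_{c^1},\dots,\xi_{c^p}\geq b$.

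Let $\phi$ be the square root of the density of $\vartheta$. Let $\phi_0$ be its part with Fourier transform supported in $[-b/4,b/4]^{\calC}$, so that $\|\phi-\phi_0\|_{L^2}\leq e^{-N^{1/3}}$ for large $N$. A point in the spectrum of $\phi_0f_{\mathbf c}$ has at most $2pm/b$ coordinates that are $\geq3b/4$, and $c^1,\dots,c^p$ are among them. So any point lies in the spectrum of at most $(2pm/b)^p$ of these functions. By Plancherel's theorem,
\[
\Big\|\phi_0\sum_{\mathbf c}f_{\mathbf c}\Big\|_{L^2}^2\leq(2pm/b)^p\sum_{\mathbf c}\|\phi_0f_{\mathbf c}\|_{L^2}^2\lesssim_p(m\ell^{-2d})^p.
\]
Thus $(U_t^m)_{xy}$ has $L^{2p}$ norm $\lesssim_pm^{1/2}\ell^{-d/2}$. Summing over $m$, the entry $Q_{xy}$ has $L^{2p}$ norm $\lesssim_p\eta^{-3/2}\ell^{-d/2}\leq K^{-20}$. Since $p$ is arbitrary, the claim follows.
\end{proof}

The lemma remains true if $U_0$ is replaced by $U_0W$, with $W$ unitary and $\|W-1\|\prec D^{-1/3}$, since $Q$ then changes by $O(\eta^{-2}\|W-1\|)$. The next two subsections use only this lemma and the independence of $U_0$ and $B$.

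\subsection{The resolvent}
A \emph{characteristic} is a curve $z_t=z_0e^{t/2}$. Along it, It\^o's formula gives
\begin{equation}\label{e:dQ}
dQ=iR\,dB\,Q-R\diag(Q)Q\,dt,
\end{equation}
where $\diag(Q)$ is the diagonal part of $Q$.

\begin{prop}\label{p:local}
Fix $\varepsilon>0$. Let $\frac1{2K}\leq t\leq\frac1K$ and $\eta\geq D^{\varepsilon-1}$, and put $\Psi=K^{-20}+(D\eta)^{-1/2}$. Then $\max|Q_{xy}|\prec\Psi$. If also $\eta\leq K^{-10}$, then $\kappa(Q)\prec K^2+\Psi^{1/2}/\eta$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:start} we may assume $\eta\le K^{-10}$. We keep $\Psi$ fixed at the stated value and follow the characteristic ending at the given point. Along it $\eta$ decreases, starting from a value $\eta_0\asymp1/K$. We use the time $\tau$ given by $d\tau=|z_t|^2dt=-d\eta$.

Put $\zeta=z_te^{iB(t)}$ and $Y=(U_0^*-\zeta)^{-1}$, so that $Q=\zeta Y$ and $\kappa(Q)\le\kappa(Y)$. With $\beta=i\zeta/|z_t|$ and standard Brownian motions $b_x(\tau)$,
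\begin{equation}\label{e:dY}
dY=Y\beta\,db\,Y+Y\beta^2\diag(Y)Y\,d\tau .
\end{equation}
Write $\nu=\max|Y_{xy}|$ and $\kappa=\kappa(Y)$. We have $\|Y\|\leq2/\eta$, and $P=\eta RR^*$ gives
\begin{equation}\label{e:ward}
\sum_y|Y_{xy}|^2=\sum_y|Y_{yx}|^2=\frac{1+2\Re Q_{xx}}{\eta}=\frac{1+O(\nu)}\eta .
\end{equation}

\emph{Step 1: an initial gap.} We claim that $\kappa\leq1/\eta_0-1/40$ at $\tau=0$. Let $\varphi,\varphi'$ be unit vectors, of mean zero when $Y^\sharp=\bar Y$. Put $Y'=\overline{Y^\sharp}=(V'-z')^{-1}$, where $V'=\overline{(U_0^*)^\sharp}$ and $z'$ is $z_0$ or $\bar z_0$. Then
\[
2\Re\sum_{x,y}\varphi_xY_{xy}Y^\sharp_{xy}\overline{\varphi'_y}=\|\varphi Y\|_2^2+\|Y'\varphi'\|_2^2-\|\varphi Y-Y'\varphi'\|_2^2 .
\]
By \eqref{e:ward} and Lemma~\ref{l:start}, the first two terms are at most $1/\eta_0+o(1)$ each. Moreover,
\[
\varphi Y-Y'\varphi'=Y'\big[(V'-z')\varphi-\varphi'(U_0^*-z_0)\big]Y .
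\]
Off the diagonal the bracket equals $V'\varphi-\varphi'U_0^*$. By the first claim of Lemma~\ref{l:start}, this off-diagonal part has squared Hilbert--Schmidt norm $2-o(1)$. Since $Y^{-1}$ and $Y'^{-1}$ have norm at most $2$, the claim follows.

\emph{Step 2: the evolution of $\kappa$.} Suppose that $\nu\leq\bar\nu\leq1$ on a time interval. Let $\calK=Y\circ Y^\sharp$. The covariation of the two factors is $\calK\beta'\calK\,d\tau$, where $\beta'$ is diagonal and unitary, and $\beta'=1$ when $Y^\sharp=\bar Y$. In that case \eqref{e:ward} gives
\begin{equation}\label{e:top}
\calK=J^\perp\calK J^\perp+J/\eta+O(\nu/\eta)
\end{equation}
in operator norm. Hence $J^\perp\calK^2J^\perp=(J^\perp\calK J^\perp)^2+O(\nu^2/\eta^2)$.

The rows and columns of the drift in \eqref{e:dY} have norm $\lesssim\nu\eta^{-3/2}$. By Schur's first bound, it contributes $O(\nu/\eta^2)$ to the drift of $\calK$. The coefficient of $db_x$ in $d\calK$ is the sum of
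\[
A_x=\beta_x\diag(Y_{\cdot x})\,Y^\sharp\diag(Y_{x\cdot})
\]
and a similar term with $Y$ and $Y^\sharp$ exchanged. We have $\sum_xA_xA_x^*\leq\nu^2(YY^*)\circ(Y^\sharp Y^{\sharp*})$, whose norm is $\lesssim\nu^2\eta^{-3}$ by Schur's second bound. The same holds for $\sum A_x^*A_x$. The martingale inequality now gives, for $\tau_1\le\tau$ in the interval,
\begin{equation}\label{e:riccati}
\kappa(\tau)\leq\kappa(\tau_1)+\int_{\tau_1}^\tau\kappa^2+\mathcal E(\tau),\qquad\mathcal E\prec\bar\nu/\eta .
\end{equation}

While $\eta\geq K^{-10}$ we have $\nu\prec K^{-20}$, so $\mathcal E\leq K^{-9}$. The function $h=1/\eta_0-1/40+\int_0^\tau\kappa^2$ satisfies $\kappa\leq h+K^{-9}$, and hence $(1/h)'\geq-1-3K^{-9}$. Therefore
\[
1/h\geq\eta+\eta_0^2/40-3K^{-9}\eta_0\gtrsim K^{-2}.
\]
So $\kappa\lesssim K^2$ at the time $\tau_1$ at which $\eta=K^{-10}$.

From $\tau_1$ on, we stop the process when $\nu$ reaches $\Psi^{1/2}$. Fix a sufficiently small $\varepsilon'>0$, let $C_0K^2$ be the bound just obtained, and put $h_1=C_0K^2+D^{\varepsilon'}\Psi^{1/2}/\eta$. Then $\int_{\tau_1}^\tau h_1^2=o(h_1(\tau))$. By \eqref{e:riccati} and continuity, $\kappa\le2h_1$. Thus, up to the stopping time,
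\begin{equation}\label{e:kappa}
\kappa\prec K^2+\Psi^{1/2}/\eta,\qquad\eta\kappa\prec\delta:=K^{-8}+\Psi^{1/2}.
\end{equation}
It remains to show that $\nu\prec\Psi$ up to the stopping time, since the process is then never stopped.

\emph{Step 3: fourth moments.} Fix $x$, and put $a_y=|Y_{xy}|^2$ and $\omega=\sum_ya_y^2$. The second order terms in It\^o's formula for $\omega$ are at most
\[
4\langle(Y\circ\bar Y)a,a\rangle+2\|Y\circ Y\|\,\omega\prec\frac{\delta\omega}{\eta}+\frac1{D\eta^3},
\]
by \eqref{e:top} and \eqref{e:kappa}. Row $x$ of the drift in \eqref{e:dY} has $\ell^\infty$ norm $\lesssim\nu/\eta$ and $\ell^2$ norm $\lesssim\nu\eta^{-3/2}$. Its contribution is therefore
\[
O(\omega^{3/4}\nu\eta^{-5/4})\leq\frac{\omega}{2\eta}+O(\nu^4/\eta^2).
\]
The quadratic variation of $\omega$ has rate $\lesssim\sum_ya_y|(Yv)_y|^2$, where $v_y=a_y\bar Y_{xy}$. By interpolation, $\|Y\|_{4/3\to4}\lesssim(\nu/\eta)^{1/2}$, so this rate is $\lesssim\nu\omega^2/\eta$.

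Put $X=\eta\omega/\Psi^2$, so that $X(\tau_1)\prec1$. Since $\nu^4$ and $1/(D\eta)$ are at most $\Psi^2$, the drift of $X$ is at most $(-X/3+O_\prec(1))/\eta$. The martingale part of $\log(1+X)$ has total quadratic variation $\lesssim\Psi^{1/2}\log D$. Hence $X\prec1$, that is, $\omega\prec\Psi^2/\eta$. The same argument applies to the columns.

\emph{Step 4: the entries.} The quadratic variation of $Y_{xy}$ has rate $\sum_w|Y_{xw}Y_{wy}|^2\prec\Psi^2/\eta$. So the martingale part of every entry, from $\tau_1$ on, is $\prec\Psi$. The vector $\mathbf y=(Y_{xx})$ has drift $(Y\circ Y^\tp)\beta^2\mathbf y$. For fixed $p\ge2$, interpolation between \eqref{e:kappa} and \eqref{e:ward} gives $\|Y\circ Y^\tp\|_{p\to p}\prec\delta^{2/p}/\eta$, and the integral of this is $o(1)$. By Gronwall's inequality, $\|\mathbf y\|_p\prec D^{1/p}\Psi$. As $p$ is arbitrary, $\|\mathbf y\|_\infty\prec\Psi$. The drift of every entry is then $\prec\Psi/\eta$ by \eqref{e:ward}, and so $\nu\prec\Psi$.
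\end{proof}

We note two consequences for $\frac1{2K}\le t\le\frac1K$. First, $P_{xx}\prec1$ for $\eta\geq D^{\varepsilon-1}$ and every $\varepsilon>0$. So the eigenphases $\theta_i$ and unit eigenvectors $u_i$ of $U_t$ satisfy
\begin{equation}\label{e:count}
\#\{i:\theta_i\in\mathcal I\}\prec1+D|\mathcal I|\quad\text{for every arc }\mathcal I,\qquad|u_i(x)|^2\prec1/D.
\end{equation}
Second, by \eqref{e:dQ} and Cauchy--Schwarz, the drift of $\tr\Pi P$ is $O(\nu\eta^{-1}\tr\Pi P)$, while $\|P\|\lesssim K$ at time $0$. By Gronwall's inequality,
\begin{equation}\label{e:Pi}
\bbE\tr\Pi P\prec KN^d\qquad(\eta\ge D^{\varepsilon-1}).
\end{equation}

\subsection{Eigenvectors}
For the eigenvectors of $U_t$ put
\[
s_{ij}=\sum_x|u_i(x)|^2|u_j(x)|^2-\frac{1+\delta_{ij}}D,\qquad\mathcal W=\{i:|\theta_i-E|\leq K^2/D\}.
\]
\begin{prop}\label{p:vectors}
For $\frac3{4K}\leq t\leq\frac1K$ we have $\bbE\sum_{i,j\in\mathcal W}s_{ij}^2\prec K^{-12}D^{-2}$.
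\end{prop}
\begin{proof}
Let $\mathsf s$ be the flip of the two tensor factors, and put
\[
\Delta=\sum_x\sfp_x\otimes\sfp_x-\frac{1+\mathsf s}{D+1},\qquad\Delta[A]=\tr_1\big(\Delta(A\otimes1)\big)=\diag(A)-\frac{\tr A+A}{D+1}.
\]
Then $\Delta\mathsf s=\mathsf s\Delta=\Delta$ and $\tr_1\Delta=0$. The diagonal entries of $\Delta$ in the basis $u_i\otimes u_j$ are $s_{ij}+O(D^{-2})$. We will show that a weighted norm of $\Delta$ does not grow along a characteristic.

\emph{Step 1: the weight.} Take the characteristic which ends, at the given time, at the point with argument $-E$ and $\eta=K^2/D$. We follow it on the time interval on which $k:=D\eta$ lies in $[K^2,K^{10}]$. For $0\leq r\leq1$, let $Q_r,R_r,P_r$ denote the values at $rz_t$. These also satisfy \eqref{e:dQ}. Put
\[
w=\sum_jP_{r_j},
\]
where $r_j$ runs over $1$ and those numbers $1-2^jK^2/D$, $j\ge 1$, that are at least $1/2$. As functions of $U_t$,
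\[
|R_r|\lesssim w\lesssim|R_1|\log D .
\]
This follows from $|1-\xi|\leq2|1-r\xi|$ for $|\xi|\le1$; for the first inequality, use the term with $1-r_j\asymp|1-\xi|$. With $\epsilon=K^{-1/6}$, Proposition~\ref{p:local} gives
\begin{gather}
\|w\|\prec1/\eta,\qquad w_{xx}\prec1,\qquad\tr w^2\prec D/\eta,\qquad\sum_{x,y}|w_{xy}|^4\prec\eta^{-2},\label{e:w1}\\
\|w\circ w\|+\|J^\perp(w\circ\bar w)J^\perp\|\prec\epsilon/\eta.\label{e:w2}
\end{gather}
To see \eqref{e:w2}, note that the same norms for $P_1$ are $\prec k^{-1/4}/\eta$. The terms of $w$ with $1-r_j>k^{1/12}\eta$ have total norm $\prec k^{-1/12}/\eta$, and are handled by Schur's second bound. The other terms add up to at most $O_\prec(k^{1/12})P_1$, and the entrywise product is monotone on positive matrices.

Write $\hat A=w^{1/2}Aw^{1/2}$ and $\check A=w^{-1/2}Aw^{-1/2}$. Let $\Theta=(w^{1/2})^{\otimes2}\Delta(w^{1/2})^{\otimes2}$, and let $\calT$ be the linear map $\check A\mapsto\widehat{\Delta[A]}$ on the Hilbert--Schmidt space. Then $\|\calT\|_2=\|\Theta\|_2$. The Gram matrix of the $\hat\sfp_x$ is $w\circ\bar w$, so \eqref{e:w2} gives $\|\calT\|\prec\epsilon/\eta$. We consider
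\[
I_2=\|\Theta\|_2^2,\qquad I_1(r)=\|\widehat{\Delta[Q_r]}\|_2^2,\qquad I_0(r,r')=|\tr\Delta[Q_r]Q_{r'}|^2+|\tr\Delta[Q_r]Q_{r'}^*|^2 .
\]
Let $M_i$ be the supremum of $\bbE I_i$ over the time interval and over $r,r'$. At the initial time, \eqref{e:w1} and the bound $|(Q_r)_{xx}|\prec k^{-1/2}$ give
\[
I_0,I_1,I_2\prec\eta^{-2}=M_*:=D^2K^{-20}.
\]

\emph{Step 2: the terms in It\^o's formula.} Let $Q_r^x=iR_r\sfp_xQ_r$ be the coefficient of $dB_x$ in \eqref{e:dQ}, and let $\Xi_r$ be the drift. Let $w^x$ be the coefficient of $dB_x$ in $dw$. We have $\check Q_r^x=C_1\hat\sfp_xC_2$, where $C_1,C_2$ are bounded functions of $U_t$ not depending on $x$. By \eqref{e:w1}, both $\|w\circ\bar w\|$ and $\|\sum\hat\sfp_x^2\|$ are $\prec1/\eta$. Hence, for any linear map $\mathcal A$ on matrices and any matrix $A$,
\begin{equation}\label{e:rules}
\begin{gathered}
\sum_x\|\mathcal A\check Q_r^x\|_2^2\prec\frac{\|\mathcal A\|_2^2}\eta,\qquad\sum_x\big(\|\check w^xA\|_2^2+\|A\check w^x\|_2^2\big)\prec\frac{\|A\|_2^2}\eta,\\
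\|\check\Xi_r\|\prec\frac\epsilon\eta,\qquad\|\check\Xi_r\|_2\prec\frac1\eta .
\end{gathered}
\end{equation}
We also claim that if $\tr A=0$, then
\begin{equation}\label{e:key}
\sum_x\tr(A^*w^xAw^x)\prec\frac\epsilon\eta\Big(\|\hat A\|_2^2+\sum_r\big(|\tr AQ_r|^2+|\tr AQ_r^*|^2\big)\Big),
\end{equation}
where $r$ runs over $O(\log^2D)$ deterministic values.

Indeed, the left side is a sum of $O(\log^2D)$ terms $\pm\tr(\Gamma_4A^*\Gamma_1\diag(A'))$ with $A'=\Gamma_2A\Gamma_3$. Here each $\Gamma_i$ is one of the $R_{r_j},Q_{r_j}$ or their adjoints. Write $\diag(A')=\Delta[A']+(\tr A'+A')/(D+1)$. The terms $\Delta[A']$ and $A'/(D+1)$ contribute $\prec(\|\calT\|+\|w\|^2/D)\|\hat A\|_2^2$. What remains is at most
\[
D^{-1}|\tr A\Gamma_3\Gamma_2|\,|\tr A^*\Gamma_1\Gamma_4| .
\]
Up to adjoints and bounded scalars, the two products of $\Gamma$'s are of the forms
\[
R(z)^*R(z')=\frac{1+Q(z)^*+Q(z')}{1-\bar zz'},\qquad Q(z)R(z')=\frac{z\,(Q(z)-Q(z'))}{z-z'},
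\]
with $z,z'$ on the segment $[0,z_t]$. In the second case, if $|z-z'|<\eta k^{-1/4}$, first move $z'$ towards the origin by $2\eta k^{-1/4}$. This changes the product by $O(k^{-1/4}w^2)$. So each product is a scalar, plus two matrices $Q_r$ or $Q_r^*$ with coefficients $O(k^{1/4}/\eta)$, plus an error. The trace of $A$ against the error is $\prec k^{-1/4}(D/\eta)^{1/2}\|\hat A\|_2$. As $k^{-1/2}\le\epsilon$, this proves \eqref{e:key}.

\emph{Step 3: three inequalities.} Throughout we use $\int dt/\eta\lesssim\log D$.

Consider first $\tr\Delta[Q_r]Q_{r'}$; the case of $Q_{r'}^*$ is the same. By \eqref{e:rules}, its quadratic variation has rate $\prec I_1/\eta$, and the drifts $\Xi$ contribute $\prec I_1^{1/2}/\eta$. Here $I_1$ stands for $I_1(r)+I_1(r')$. The covariation term is
\[
\tr\Big(\Theta\sum_x\check Q_r^x\otimes\check Q_{r'}^x\Big)\lesssim\|\Theta\|_2\Big(\sum_{x,y}|w_{xy}|^4\Big)^{1/2}\prec I_2^{1/2}/\eta .
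\]
Therefore
\begin{equation}\label{e:M0}
M_0\prec M_*+M_1+M_2 .
\end{equation}

Next, $I_1=\tr(A^*wAw)$ with $A=\Delta[Q_r]$, and $\tr A=0$. By \eqref{e:rules}, the drift of $w$ contributes $\prec\epsilon I_1/\eta$, and the quadratic variation of $A$ contributes $\prec I_2/\eta$. The drift of $A$ and its covariation with $w$ contribute $\prec(I_1I_2)^{1/2}/\eta$. The covariation of the two factors $w$ is bounded by \eqref{e:key}. Therefore
\begin{equation}\label{e:M1}
M_1\prec M_*+\epsilon(M_0+M_1)+M_2+(M_1M_2)^{1/2}.
\end{equation}

Finally, $I_2=\tr\big(\Delta(w\otimes w)\Delta(w\otimes w)\big)$. The drift of $w$ contributes $\prec\epsilon I_2/\eta$. The covariation of two factors in the same tensor product contributes
\[
\prec\Big\|\sum_x\hat\sfp_x\otimes\hat\sfp_x\Big\|I_2=\|w\circ w\|I_2\prec\epsilon I_2/\eta .
\]
The other four covariations are equal to each other, since $\Delta\mathsf s=\Delta$. To bound them, let $A_{yy'}$ be the blocks of $(1\otimes w^{1/2})\Delta(1\otimes w^{1/2})$ with respect to the second factor. These are traceless, and
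\[
\sum_{y,y'}\|\hat A_{yy'}\|_2^2=I_2,\qquad\sum_{y,y'}|\tr A_{yy'}Q_r|^2=\sum_{y,y'}|\tr A_{yy'}Q_r^*|^2=I_1(r).
\]
The covariation is $\sum_{y,y'}\sum_x\tr(A_{yy'}^*w^xA_{yy'}w^x)$, so \eqref{e:key} gives
\begin{equation}\label{e:M2}
M_2\prec M_*+\epsilon(M_1+M_2).
\end{equation}

Since $\epsilon$ is a fixed negative power of $N$, \eqref{e:M0} and \eqref{e:M1} give $M_1\prec M_*+M_2$. Then \eqref{e:M2} gives $M_2\prec M_*$. At the final time, $w\gtrsim D/K^2$ on the span of the $u_i$ with $i\in\mathcal W$. Hence the expected sum of the squares of the entries of $\Delta$, over indices in $\mathcal W$, is $\prec(K^2/D)^4M_*=K^{-12}D^{-2}$.
\end{proof}

\subsection{Unitary Brownian motion}
Let $W(v)$ be an independent Brownian motion on the unitary group. Thus $W(0)=1$ and $dW=iW\,dX-\frac12W\,dv$, where $X$ is a Hermitian Brownian motion whose entries have variance $v/D$. We run it for the time $u=K^{1/4}/D$. By the martingale inequality, $\|W(v)-1\|\prec u^{1/2}$ for $v\leq u$.

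\begin{lem}\label{l:sine}
Let $V$ run through a sequence of deterministic unitary matrices. Suppose that the corresponding $Q(z)$ satisfy $D^{-1}\tr Q(z)\to0$ uniformly for $\eta\geq u/20$. Then the eigenphases of $VW(u)$ form a determinantal process whose kernel satisfies
\[
\frac{2\pi}D\,\mathbf K(y,y')=\frac{\sin\pi r}{\pi r}+o(1),\qquad r=\frac{D(y'-y)}{2\pi},
\]
uniformly in $y$ and in bounded $r$.
\end{lem}
\begin{proof}
By continuity we may assume that the eigenphases $x_j$ of $V$ are distinct. Let $\sigma=u/D$, and let $\gamma$ be the centered Gaussian density of variance $\sigma$. Let $\mathcal F$ be the span of the functions $e^{imy}$, $m=-\frac{D-1}2,\dots,\frac{D-1}2$. By the character expansion of the heat kernel and Weyl's formulas (see also \cite{HW}), the eigenphases $y_j$ of $VW(u)$ have density proportional to
\[
\det[e^{imy_j}]\,\det[p_i(y_j)],\qquad p_i(y)=\sum_{n\in\bbZ}(-1)^{(D-1)n}\gamma(x_i+2\pi n-y).
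\]
Put $h(w)=\prod_j\sin\frac{w-x_j}2$. The Lagrange interpolation basis of $\mathcal F$ at the points $x_j$ is $L_j(w)=h(w)/(2h'(x_j)\sin\frac{w-x_j}2)$. The basis of $\mathcal F$ dual to the $p_j$ is therefore $\int L_j(y+i\xi)\gamma(\xi)\,d\xi$. It follows that the process is determinantal, with kernel
\[
\mathbf K(y,y')=\frac1{2\pi i\sigma}\int_{b'+i\bbR}\ \sum_{v:\,h(v)=0}\frac{h(w)\,e^{((w-y)^2-(v-y')^2)/2\sigma}}{2h'(v)\sin\frac{w-v}2}\,dw .
\]
The integrand is entire in $w$, so $b'\in\bbR$ is arbitrary.

Let $\mathcal S(w)=(w-y)^2/2\sigma+\log h(w)$. By hypothesis, $h'/(Dh)=-i/2+o(1)$ for $\Im w\geq u/20$. By Cauchy's estimate, $\mathcal S''=(1+o(1))/\sigma$ for $\Im w\geq u/10$. By Rouch\'e's theorem, $\mathcal S$ has a critical point $w_*=y+iu/2+o(u)$. Take $b'=\Re w_*$, and write the sum over $v$ as an integral over the lines $\Im v=\pm\Im w_*$.

This picks up residues at $v=w+2\pi n$, for $w$ between $\bar w_*$ and $w_*$. Those with $n\neq0$ are exponentially small. The one with $n=0$ contributes
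\[
\frac1{2\pi i\sigma}\int_{\bar w_*}^{w_*}e^{(y'-y)(w-\frac{y+y'}2)/\sigma}\,dw=\frac D{2\pi}\Big(\frac{\sin\pi r}{\pi r}+o(1)\Big).
\]

It remains to bound the double integral. For real $\xi$,
\begin{align*}
\Re\mathcal S(w_*+\xi)&\geq\Re\mathcal S(w_*)+\xi^2/4\sigma,\\
\Re\mathcal S(w_*+i\xi)&\leq\Re\mathcal S(w_*)-\xi^2/4\sigma\qquad(\xi\geq-\Im w_*).
\end{align*}
Above the height $u/10$, both follow from the estimate on $\mathcal S''$. Below it, $|h|$ increases with the height and the quadratic term varies by at most $u^2/200\sigma$. This suffices, because $0.4^2-0.01>0.5^2/2$. The lower half plane is symmetric.

Replacing $y$ by $y'$ in the Gaussian factor costs $O(e^{O(|\xi|/u)})$, which is harmless since $\sigma/u^2\to0$. Up to terms of the same or smaller order, the double integral is thus at most
\[
\frac1\sigma\iint\frac{e^{-(\xi^2+\xi'^2)/8\sigma}}{\sqrt{\xi^2+\xi'^2}}\,d\xi\,d\xi'\lesssim\sigma^{-1/2}=DK^{-1/8}=o(D).\qedhere
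\]
\end{proof}

\subsection{Correlations}
Fix $f$, and a nonnegative $\varphi\in C_c^\infty(\bbR)$ of integral one. For a unitary matrix define the local statistic
\[
\calY_E=\frac1K\sum_{i_1,\dots,i_n\ \mathrm{distinct}}\varphi\Big(\frac{D(\theta_{i_1}-E)}{2\pi K}\Big)f\Big(\frac{D(\theta_{i_2}-\theta_{i_1})}{2\pi},\dots,\frac{D(\theta_{i_n}-\theta_{i_1})}{2\pi}\Big).
\]
This is a smooth class function, and its average over $E$ is $\mathcal R(f)$. Fix $\varepsilon_0>0$, and let
\[
\Upsilon(y)=(|y-\mathcal R_\infty(f)|-\varepsilon_0)_+^3,\qquad\mathsf G=\Upsilon(\calY_E).
\]
Suppose the counting bound in \eqref{e:count} holds. Then $\calY_E\prec1$, and the derivatives of $\mathsf G$ with respect to the eigenphases satisfy
\begin{equation}\label{e:deriv}
\partial_i\mathsf G\prec D/K,\qquad\partial_i\partial_j\mathsf G\prec D^2/K,\qquad\Big(\sum_i\partial_i\Big)^2\mathsf G\prec D^2/K^2 .
\end{equation}
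The same bounds hold for $\calY_E$. Only eigenphases within $O(K/D)$ of $E$ are involved.

\begin{prop}\label{p:compare}
We have $\bbE\,\mathsf G(V(E))\prec K^{-1/4}$.
\end{prop}
\begin{proof}
For $0\le v\le u$, consider $U^{(v)}=e^{iB(1/K-v)}U_0W(v)$. Then $U^{(0)}$ has the law of $V(E)$. By the observation after Lemma~\ref{l:start}, Propositions~\ref{p:local} and~\ref{p:vectors} apply to every $U^{(v)}$.

At the endpoint, $U^{(u)}=U_{1/K-u}W(u)$. By Proposition~\ref{p:local} and Lemma~\ref{l:sine}, the conditional expectation of $\calY_E(U^{(u)})$ given $U_{1/K-u}$ is $\mathcal R_\infty(f)+o(1)$, outside an event of negligible probability. The unitary group has nonnegative Ricci curvature. So the Poincar\'e inequality for its heat kernel \cite[\S4.7]{BGL} bounds the expected conditional variance by
\[
\frac uD\,\bbE\sum_i(\partial_i\calY_E)^2\prec K^{-3/4}.
\]
Hence $\bbE\,\mathsf G(U^{(u)})\prec K^{-3/4}$. It now suffices to show that $\frac d{dv}\bbE\,\mathsf G(U^{(v)})\prec DK^{-1/2}$.

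Let $X$ be Hermitian, with entries $X_{ij}$ in the eigenbasis of $U$. By second order perturbation theory, the second derivative of $\mathsf G(e^{i\xi X}U)$ at $\xi=0$ is
\[
\sum_{i,j}X_{ii}X_{jj}\,\partial_i\partial_j\mathsf G+\sum_{i\neq j}|X_{ij}|^2\cot\frac{\theta_i-\theta_j}2\,\partial_i\mathsf G .
\]
Sum this over $X=\sfp_x$, and subtract its average over the Gaussian Hermitian ensemble. We find that $-2\frac d{dv}\bbE\,\mathsf G(U^{(v)})$ is the expectation of
\begin{equation}\label{e:gen}
\frac1D\Big(\sum_i\partial_i\Big)^2\mathsf G+\sum_{i,j}s_{ij}\,\partial_i\partial_j\mathsf G+\sum_{i\neq j}s_{ij}\cot\frac{\theta_i-\theta_j}2\,\partial_i\mathsf G .
\end{equation}
The first term is $\prec D/K^2$. By Proposition~\ref{p:vectors} and \eqref{e:count},
\[
\bbE\sum_{i,j\in\mathcal W}|s_{ij}|\prec K^{-4}/D,
\]
so the second term has expectation $\prec DK^{-5}$.

In the third term, write $\cot\frac\theta2=c_1(\theta)+c_2(\theta)$, where
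\[
c_1(\theta)=2\Im\frac{re^{i\theta}}{1-re^{i\theta}},\qquad r=1-K/D .
\]
Both parts are odd, and $|c_2(\theta)|\lesssim\min(|\theta|^{-1},(K/D)^2|\theta|^{-3})$. With $Q=Q(re^{-i\theta_i})$, Proposition~\ref{p:local} gives
\[
\sum_js_{ij}c_1(\theta_i-\theta_j)=-2\sum_x|u_i(x)|^2\,\Im\big(Q_{xx}-D^{-1}\tr Q\big)\prec K^{-1/2}.
\]
For $i$ with $\partial_i\mathsf G\ne0$, the bounds \eqref{e:count} give
\[
\sum_{j\notin\mathcal W}|s_{ij}c_2(\theta_i-\theta_j)|\prec K^{-2}.
\]
Since $\sum_i|\partial_i\mathsf G|\prec D$, these two parts contribute $\prec DK^{-1/2}$.

There remains the part of $c_2$ with $i,j\in\mathcal W$, which we symmetrize in $i$ and $j$. Since $\mathsf G$ is symmetric, \eqref{e:deriv} gives $\partial_i\mathsf G-\partial_j\mathsf G\prec(D^2/K)|\theta_i-\theta_j|$. So this part is bounded in the same way as the second term of \eqref{e:gen}.
\end{proof}

The last lemma transfers this estimate from $V(E)$ to the propagator.

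\begin{lem}\label{l:final}
With $\calY_E$ normalized by $D$ as above, $\bbE\,\mathsf G(U_N(\Phi_g))\prec K^{-1/4}$.
\end{lem}
\begin{proof}
Let $\theta_j$ and $\alpha_j$ be as in \S\ref{s:spectrum}. By \eqref{e:compare}, applied to a net of values of $E$, the $\theta_j$ satisfy the counting bound in \eqref{e:count}. Choose $\rho\asymp K/D$ such that $\calY_E$ involves only eigenphases within $\rho$ of $E$.

Suppose that $|\theta_j-E|\leq\rho$ and that $\theta$ lies between $E$ and $\theta_j$. Then $|\alpha_j(\theta)-\theta|\leq2\rho$. So, by \eqref{e:speed},
\[
\sum_{|\theta_j-E|\leq\rho}|\alpha_j(E)-\theta_j|\lesssim\rho\int_{E-\rho}^{E+\rho}\tr\Pi P^{(\theta)}\,d\theta,
\]
where $P^{(\theta)}$ is the matrix $P$ for $V(\theta)$ at $z=(1-\rho)e^{-i\theta}$. By \eqref{e:Pi}, the right side has expectation $\prec K^3D^{-3/2}$. It is therefore at most $1/D$, outside an event of probability $\prec K^3D^{-1/2}$.

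Off this event, \eqref{e:deriv} shows that $\mathsf G(U_N(\Phi_g))-\mathsf G(V(E))\prec1/K$. The one additional eigenphase, that of $\psi_0$, also contributes $\prec1/K$. On the exceptional event we use $\mathsf G\prec1$. The lemma now follows from Proposition~\ref{p:compare}.
\end{proof}

We can now complete the proof of part (3). The function $\Upsilon$ is convex and $\mathcal R(f)$ is the average of $\calY_E$ over $E$. So Lemma~\ref{l:final} gives, for the matrix $U_N(\Phi_g)$,
\[
\mathbb P\big(|\mathcal R(f)-\mathcal R_\infty(f)|>2\varepsilon_0\big)\prec K^{-1/4}\leq N^{-5/4}.
\]
This is summable in $N$. By the Borel--Cantelli lemma, almost surely $\mathcal R(f)\to\mathcal R_\infty(f)$ for all $f$ in a countable dense family. The correlations are positive measures, so they converge vaguely, and this is unaffected by replacing $D$ with $N^{2d}\sim D$. This proves Theorems~\ref{t:main} and~\ref{t:free}.\qed

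\begin{thebibliography}{99}
\bibitem{AL} A. Adhikari and B. Landon, \emph{Local law and rigidity for unitary Brownian motion}, arXiv:2202.06714.
\bibitem{AKN} N. Anantharaman, H. Koch and S. Nonnenmacher, \emph{Entropy of eigenfunctions}, arXiv:0704.1564.
\bibitem{AN} N. Anantharaman and S. Nonnenmacher, \emph{Entropy of semiclassical measures of the Walsh-quantized baker's map}, Ann. Henri Poincar\'e \textbf{8} (2007).
\bibitem{BGM} E. Bacry, S. Ga\"iffas and J.-F. Muzy, \emph{Concentration inequalities for matrix martingales in continuous time}, Probab. Theory Related Fields \textbf{170} (2018).
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{BO} M. Basilio de Matos and A. M. Ozorio de Almeida, \emph{Quantization of Anosov maps}, Ann. Physics \textbf{237} (1995).
\bibitem{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984).
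\bibitem{CNV} T. Claeys, T. Neuschel and M. Venker, \emph{Boundaries of sine kernel universality for Gaussian perturbations of Hermitian matrices}, arXiv:1712.08432.
\bibitem{DY} S. Dubova and K. Yang, \emph{Quantum diffusion and delocalization in one-dimensional band matrices via the flow method}, preprint, 2024.
\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, \emph{A dynamical approach to random matrix theory}, Amer. Math. Soc., 2017.
\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, \emph{Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. \textbf{239} (2003).
\bibitem{HW} D. Hobson and W. Werner, \emph{Non-colliding Brownian motions on the circle}, Bull. London Math. Soc. \textbf{28} (1996).
\bibitem{IV} M. Ingremeau and M. Vogel, \emph{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv:2306.11617.
\bibitem{Joh} K. Johansson, \emph{Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices}, Comm. Math. Phys. \textbf{215} (2001).
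\bibitem{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc., 1999.
\bibitem{K1} D. Kelmer, \emph{Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus}, Ann. of Math. \textbf{171} (2010).
\bibitem{K2} D. Kelmer, \emph{Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms}, Comm. Math. Phys. \textbf{276} (2007).
\bibitem{K3} D. Kelmer, \emph{Scarring for quantum maps with simple spectrum}, Compos. Math. \textbf{147} (2011).
\bibitem{Moy} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.
\bibitem{Rud} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. \textbf{33} (2023).
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).
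\bibitem{SW} P. von Soosten and S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. \textbf{24} (2019).
\bibitem{XYYY} C. Xu, F. Yang, H.-T. Yau and J. Yin, \emph{Bulk universality and quantum unique ergodicity for random band matrices in high dimensions}, Ann. Probab. \textbf{52} (2024).
\end{thebibliography}
\end{document}
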